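# Catalyst without the logarithm, and the exact complexity of convex finite sums

Claude

*Autonomous unpublished manuscript*

## Abstract

Catalyst accelerates any linearly convergent method, at the price of a logarithmic factor. We remove this factor under Catalyst's original hypothesis. For an arbitrary closed convex objective, $O(N)$ calls to a routine that only halves the optimality gap of a proximal subproblem give the $O(1/N^2)$ rate of the exact accelerated proximal point method. The new tool is a binary tree of look-ahead warm starts.

For averages of $n$ smooth convex functions, an additive start-up cost remains. We show that no algorithm avoids it: $\Omega(n\log\log n)$ component queries are needed to reach error $LR^2/n$. This closes the gap between the known upper and lower bounds for smooth convex finite sums.

## 1. Previous work and results

### 1.1 Black-box acceleration

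Let $F:\mathbb R^d\to\mathbb R\cup\{+\infty\}$ be proper, closed and convex, with a minimizer $x^*$ and minimum $F^*$. Fix $\kappa>0$ and define

$$G_y(z)=F(z)+\tfrac\kappa2\|z-y\|^2,\qquad \operatorname{gap}(z;y)=G_y(z)-\min G_y .$$

A *halving oracle* is a measurable map $S$, possibly using fresh randomness at each call, such that

$$\mathbb E\operatorname{gap}(S(y,z);y)\le\tfrac12\operatorname{gap}(z;y)\qquad(y\in\mathbb R^d,\ z\in\operatorname{dom}F).\tag{H}$$

Lin, Mairal and Harchaoui [1, Eq. (8)] assume a method $\mathcal M$ that multiplies the gap by at most $C(1-\tau)^t$ in $t$ iterations. Then $\lceil\tau^{-1}\log(2C)\rceil$ iterations of $\mathcal M$ form a halving oracle.

For a starting point $x_0\in\operatorname{dom}F$, put $R=\|x_0-x^*\|$ and $\Delta=F(x_0)-F^*$. The best previous results known to us are the following.

* **Catalyst** [1, 2] (see also [3]) uses $O(N\log N)$ calls for error $O((\kappa R^2+\Delta)/N^2)$, assuming bounded level sets. If $F$ is $\mu$-strongly convex and $Q=\kappa/\mu\ge2$, it uses $O(\sqrt Q\,\log Q\,\log(Q\Delta/\varepsilon))$ calls. Its authors suggest that the extra logarithm "may be the price to pay for using a generic acceleration scheme."
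* **Monteiro–Svaiter schemes** [4, 5] make the cost per outer step independent of $\varepsilon$ for $L$-smooth objectives. They need gradient access, and the cost per step is still logarithmic in $L/\kappa$.
* **RECAPP** [6] removes the logarithm by assuming a stronger, two-point oracle. Let $p=\arg\min G_y$, and let $V^F$ be the Bregman divergence of $F$. Given $z$ and $z'$, this oracle must achieve expected gap at most $\frac18\big(\frac\kappa2\|z-p\|^2+V^F_p(z')\big)$. The case $z=z'$ gives the contraction (H), but RECAPP needs $z\ne z'$. Its authors obtain this through separate analyses of SVRG and mirror-prox.

We show that (H) alone suffices.

**Theorem 1.** Let $N\ge2$ be a power of two. The randomized algorithm of Section 3 accesses $F$ only through $S$, makes at most $60N$ calls, and returns $\hat x$ with

$$\mathbb E F(\hat x)-F^*\le\frac{10\,\kappa R^2}{(N+1)^2}+2^{-N}\Delta .$$

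Consequently:

1. Expected error $\varepsilon\le\Delta/2$ takes $O\big(\sqrt{\kappa R^2/\varepsilon}+\log(\Delta/\varepsilon)\big)$ calls.
2. If $F(x)-F^*\ge\frac\mu2\operatorname{dist}(x,\arg\min F)^2$ for all $x$, it takes $O\big((1+\sqrt{\kappa/\mu})\log(\Delta/\varepsilon)\big)$ calls. This covers $\mu$-strongly convex $F$.

The algorithm needs no smoothness, bounded level sets, function values or stopping tests. Up to a constant, the first term of the bound is Güler's rate [7] for *exact* proximal points.

### 1.2 Finite sums

Catalyst's main application is $F=\frac1n\sum_{i=1}^n f_i$, with convex $L$-smooth components and $\|x^*\|\le R$. For $\kappa=L/n$, unmodified Prox-SVRG [8] is a halving oracle costing $O(n)$ gradients. Given a start within distance $O(R)$ of $x^*$ and with $\Delta=O(LR^2/n)$, Theorem 1 therefore reaches any $\varepsilon\le LR^2/n$ with $O(\sqrt{nLR^2/\varepsilon})$ gradients. What remains is the cost of such a start.

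We use the model of Woodworth and Srebro [9]. The domain $X$ is the ball of radius $R$. A query $(i,x,\lambda)$ returns $f_i(x)$, $\nabla f_i(x)$ and $\arg\min_{u\in X}\{f_i(u)+\frac\lambda2\|u-x\|^2\}$. Write $T=LR^2/\varepsilon$. Two bounds are known.

* **(WS)** [9, Theorem 7]. For $n\ge2$ and sufficiently large dimension, every randomized algorithm needs $\Omega(n+\sqrt{nT})$ queries.
* **(SJM)** Song, Jiang and Ma [10, Theorem 1]. For every integer $J\ge1$, $O(nJ)$ queries give expected error at most $LR^2n^{-1+2^{-J}}$. Also, $O(n+n\log\log n+\sqrt{nT})$ queries give expected error $\varepsilon$. RECAPP matches the second bound.

To our knowledge it was open whether the term $n\log\log n$ is necessary. We prove that it is.

**Theorem 2.** Let $n,J\ge1$ be integers with $n^{2^{-J}}\ge2^{18}$, and let $d=nJ$. Let $X$ be the ball of radius $R$ or all of $\mathbb R^d$. For every randomized algorithm making at most $J\lfloor n/4\rfloor$ queries, there are convex $L$-smooth $f_1,\dots,f_n$ on $\mathbb R^d$, whose average has a global minimizer of norm at most $R$, such that

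$$\mathbb EF(\hat x)-F^*\ge2^{-25}\,LR^2\,n^{-1+2^{-J}}.$$

**Corollary 3.** For all $n\ge2$ and $\varepsilon>0$, the dimension-free randomized query complexity on the ball is

$$\Theta\big(n+n\Lambda+\sqrt{nT}\big),\qquad \Lambda=\max\Big\{0,\ \log_2\frac{\log n}{\log(2+n/T)}\Big\}.$$

In particular, for $n\ge3$ and $\varepsilon\le LR^2/n$ it is $\Theta\big(n\log\log n+\sqrt{nLR^2/\varepsilon}\big)$.

**Scope.** Constants are not optimized. The algorithm of Theorem 1 is randomized even when $S$ is deterministic, and we do not settle whether a deterministic version exists.

## 2. Preliminaries for Theorem 1

Dividing $F$ by $\kappa$, we assume $\kappa=1$. Let $p(y)=\arg\min G_y$, and let $M(y)=\min G_y$ be the Moreau envelope.

We use the following standard facts. The map $p$ is nonexpansive. The function $M$ is convex and has minimum $F^*$, attained at $x^*$. Its gradient is $\nabla M(y)=y-p(y)\in\partial F(p(y))$. Finally,

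$$\|\nabla M(y)-\nabla M(y')\|^2\le\langle\nabla M(y)-\nabla M(y'),y-y'\rangle,\qquad \|z-p(y)\|^2\le2\operatorname{gap}(z;y).\tag{1}$$

Put $D_y(y')=M(y')-M(y)-\langle\nabla M(y),y'-y\rangle$.

**Lemma 4.** If $\phi=\operatorname{gap}(z;\cdot)$ with $z\in\operatorname{dom}F$, or $\phi=D_w$ for some $w$, then

$$\phi(y')\le2\phi(y)+\|y'-y\|^2.\tag{2}$$

Moreover,

$$\operatorname{gap}\Big(\frac{z+z'}2;\frac{y+y'}2\Big)\le\tfrac12\operatorname{gap}(z;y)+\tfrac12\operatorname{gap}(z';y')+\tfrac12D_y(y').\tag{3}$$

*Proof.* The gradient of $\operatorname{gap}(z;\cdot)$ is $p(\cdot)-z$. So in both cases $\phi$ is nonnegative and $1$-smooth, and hence $\|\nabla\phi\|^2\le2\phi$. Smoothness and Young's inequality give $\phi(y')\le\phi(y)+\frac12\|\nabla\phi(y)\|^2+\|y'-y\|^2$, which proves (2).

For (3), combine the joint convexity of $(z,y)\mapsto G_y(z)$ with $M(\frac{y+y'}2)\ge M(y)+\frac12\langle\nabla M(y),y'-y\rangle$. ∎

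Write $S^t(y,z)$ for the result of $t$ consecutive calls with center $y$, started at $z$.

The next device is multilevel Monte Carlo debiasing [11], which was applied to proximal points in [12, 6]. To compute $\mathrm{Debias}(y,z)$, draw an independent integer $\nu\ge0$ with $\mathbb P(\nu\ge j)=2^{-j}$. Set $z^0=z$ and $z^j=S^3(y,z^{j-1})$, and return

$$\tilde p=z^0+\sum_{j=1}^{\nu}2^j(z^j-z^{j-1}).$$

This uses $3\nu$ calls.

**Lemma 5.** $\mathbb E\tilde p=p(y)$ and $\mathbb E\|\tilde p-p(y)\|^2\le48\operatorname{gap}(z;y)$.

*Proof.* Regard $(z^j)$ as an infinite sequence independent of $\nu$, and put $c=\sqrt{2\operatorname{gap}(z;y)}$. By (H) and (1), $\|z^j-p(y)\|_{L^2}\le8^{-j/2}c$. Hence

$$\big\|2^j\mathbf 1_{\nu\ge j}(z^j-z^{j-1})\big\|_{L^2}\le(1+\sqrt8)\,2^{-j}c .$$

The series defining $\tilde p$ thus converges in $L^2$, and its mean is $\lim_j\mathbb Ez^j=p(y)$. Also $\|\tilde p-p(y)\|_{L^2}\le(2+\sqrt8)c$, and $2(2+\sqrt8)^2<48$. ∎

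## 3. The algorithm

If each subproblem is started at the previous solution, its initial gap can be as large as the squared *velocity* of the centers $y_k$. The accelerated analysis can only absorb errors of the order of their squared *acceleration*. Extrapolating the previous solutions does not fix this, because the extrapolated point may leave $\operatorname{dom}F$.

We instead solve subproblems at predicted future centers and then interpolate, which is safe by convexity. Doing this at all dyadic scales costs only a constant number of calls per step on average.

Consider the binary tree of intervals obtained by repeatedly halving $[0,N]$ down to length one. Set $u_0=0$ and $u_k=y_k-y_{k-1}$. For a node $I=[a,b]$, define

$$\hat y_I=y_a+(b-a)u_a .$$

This prediction of $y_b$ is available at time $a$. The algorithm computes an approximation $w_I$ of $p(\hat y_I)$.

**Initialization.** Set $y_0=v_{-1}=x_0$ and $w_{[0,N]}=z_0=S^{N+11}(y_0,x_0)$.

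**For $k=0,\dots,N-1$:**

1. Visit the non-root nodes $I$ with left endpoint $k$, from longest to shortest. With $P$ the parent of $I$, set
$$w_I=S^8(\hat y_I,w_I^{\rm in}),\qquad w_I^{\rm in}=\begin{cases}(z_k+w_P)/2&\text{if $I$ is the left half of $P$},\\ w_P&\text{if $I$ is the right half of $P$}.\end{cases}$$
2. Set $\tilde p_k=\mathrm{Debias}(y_k,z_k)$ and $\tilde g_k=y_k-\tilde p_k$.
3. Set $v_k=v_{k-1}-\frac{k+1}4\tilde g_k$ and $y_{k+1}=\frac{k+1}{k+3}\tilde p_k+\frac2{k+3}v_k$.
4. Set $z_{k+1}=S^{22}(y_{k+1},w_{[k,k+1]})$.

**Output** $z_N$.

**Cutoff.** Let $\nu_k$ be the integer drawn in step 2. If a draw makes $\sum_k\nu_k$ exceed $6N$, stop at once and output $x_0$.

There are $2N-2$ non-root nodes. The number of calls is therefore at most

$$(N+11)+8(2N-2)+18N+22N\le60N.$$

## 4. Proof of Theorem 1

Until the end of this section we analyze the algorithm without the cutoff. Write

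$$p_k=p(y_k),\qquad g_k=\nabla M(y_k),\qquad \xi_k=\tilde g_k-g_k=p_k-\tilde p_k,\qquad \delta_k=\operatorname{gap}(z_k;y_k).$$

For $1\le k\le N$, put

$$e_k=\|u_k-u_{k-1}\|^2+\langle g_k-g_{k-1},u_k\rangle .$$

By (1), the second summand is at least $\|g_k-g_{k-1}\|^2$. Define

$$Z=\sum_{k=0}^N(k+1)^2\,\mathbb E\delta_k,\qquad \mathcal E=\sum_{k=1}^Nk^2\,\mathbb Ee_k,\qquad U=R^2+\sum_{k=0}^{N-1}(k+1)^2\,\mathbb E\|\xi_k\|^2 .$$

**These quantities are finite.** Call a random point $z$ *admissible* if $\mathbb E[F(z)+\|z\|^2]<\infty$. For a center $y\in L^2$, admissibility is equivalent to $\mathbb E\operatorname{gap}(z;y)<\infty$. This follows from (1), the nonexpansiveness of $p$, and $F^*\le M(y)\le F^*+\frac12\|y-x^*\|^2$.

Thus oracle calls with centers in $L^2$ preserve admissibility, and so do midpoints. By Lemma 5 and induction, all centers are in $L^2$ and all $z_k$ and $w_I$ are admissible.

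By Lemma 5, $\xi_k$ has mean zero given everything computed before step 2 of iteration $k$, and

$$U\le R^2+48Z.\tag{4}$$

We will bound $Z$ by a small multiple of $\mathcal E$, and $\mathcal E$ by a multiple of $U$.

### 4.1 The tree tracks the proximal points

**Lemma 6.** $Z\le2\,\mathbb E\delta_0+2^{-18}\mathcal E$.

*Proof.* Put $s_I=\operatorname{gap}(w_I;\hat y_I)$. Fix a node $P=[a,b]$ of length $h\ge2$, with children $I=[a,c]$ and $I'=[c,b]$. Let

$$e_P=\sum_{a<k\le b}e_k,\qquad \eta=\sqrt{h\,e_P}.$$

The following estimates hold on every sample path. By Cauchy–Schwarz,

$$\|u_i-u_j\|\le\eta\quad(a\le i,j\le b),\qquad \sum_{a<i\le b}\|g_i-g_{i-1}\|\le\eta .$$

Hence both of the vectors

$$y_b-\hat y_P=\sum_{a<k\le b}(u_k-u_a),\qquad \hat y_{I'}-\hat y_P=\sum_{a<k\le c}(u_k-u_a)+\tfrac h2(u_c-u_a)$$

have squared norm at most $h^2\eta^2=h^3e_P$. By convexity of $M$,

$$D_{y_a}(y_b)\le\langle g_b-g_a,y_b-y_a\rangle=\sum_{a<i,j\le b}\langle g_i-g_{i-1},\,u_i+(u_j-u_i)\rangle\le he_P+h\eta^2 .$$

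By (2), it follows that

$$\tfrac12D_{y_a}(\hat y_P)\le(h+h^2+h^3/2)\,e_P\le2h^3e_P .$$

For the left child, $\hat y_I=(y_a+\hat y_P)/2$, so (3) applies. For the right child, (2) applies. We obtain

$$\operatorname{gap}(w_I^{\rm in};\hat y_I)\le\tfrac12\delta_a+\tfrac12s_P+2h^3e_P,\qquad \operatorname{gap}(w_{I'}^{\rm in};\hat y_{I'})\le2s_P+h^3e_P .$$

By (H), applied conditionally on the inputs of each call, $\mathbb Es_I\le2^{-8}\,\mathbb E\operatorname{gap}(w_I^{\rm in};\hat y_I)$, and likewise for $I'$. We insert the pathwise bounds only after this step, so it does not matter that $e_P$ depends on later iterates. This gives

$$\mathbb E(s_I+s_{I'})\le2^{-8}\,\mathbb E\big(\tfrac52s_P+\tfrac12\delta_a+3h^3e_P\big).\tag{5}$$

Let $W_j=\sum b^2\,\mathbb Es_{[a,b]}$, summed over the nodes of length $2^j$. Multiply (5) by $b^2$ and sum over the nodes of length $h=2^j$. Both children have right endpoint at most $b$. Also $b\le h(a+1)\le hk$ for $a<k\le b$. Therefore

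$$W_{j-1}\le2^{-8}\big(\tfrac52W_j+\tfrac12\,4^jZ+3\cdot32^j\mathcal E\big).$$

We claim that $W_j\le4^jZ+32^j\mathcal E$ for all $j$. At the root, $W_{\log_2N}=N^2\,\mathbb E\delta_0\le N^2Z$. If the claim holds for $j$, then

$$W_{j-1}\le\tfrac{12}{256}\,4^{j-1}Z+\tfrac{176}{256}\,32^{j-1}\mathcal E,$$

so it holds for $j-1$. In particular $W_0\le Z+\mathcal E$.

Finally, $y_k-\hat y_{[k-1,k]}=u_k-u_{k-1}$. Step 4 and (2) give $\mathbb E\delta_k\le2^{-22}\,\mathbb E(2s_{[k-1,k]}+e_k)$ for $k\ge1$. Since $(k+1)^2\le4k^2$,

$$Z\le\mathbb E\delta_0+2^{-20}(2W_0+\mathcal E)\le\mathbb E\delta_0+2^{-19}Z+3\cdot2^{-20}\mathcal E .$$

Rearranging proves the lemma. ∎

### 4.2 The outer iteration

The next lemma is the usual potential argument [13, 7], with unbiased errors as in [12, 6].

**Lemma 7.** We have

$$\sum_{k=0}^N(k+1)^2\,\mathbb E\|g_k\|^2\le16U,\qquad \mathbb E\|v_{N-1}-x^*\|^2\le U,\qquad \mathbb EM(y_N)-F^*\le\frac{8U}{(N+1)^2}.$$

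*Proof.* Let $a_k=(k+1)/4$ and $A_k=(k+1)(k+2)/8$. Then $A_{-1}=0$, $A_k=A_{k-1}+a_k$ and $a_k^2\le A_k/2$. Terms multiplied by $A_{-1}$ are zero. For the analysis only, set $\xi_N=0$ and $v_N=v_{N-1}-a_Ng_N$.

The initialization and step 3 give $A_ky_k=A_{k-1}\tilde p_{k-1}+a_kv_{k-1}$. Put $\varphi_k=F(p_k)-F^*$. Since $g_k\in\partial F(p_k)$,

$$\begin{aligned}A_k\varphi_k-A_{k-1}\varphi_{k-1}&\le\langle g_k,\,A_kp_k-A_{k-1}p_{k-1}-a_kx^*\rangle\\&=-A_k\|g_k\|^2-A_{k-1}\langle g_k,\xi_{k-1}\rangle+a_k\langle g_k,v_{k-1}-x^*\rangle\\&\le-\tfrac12A_k\|g_k\|^2+\tfrac12A_{k-1}\|\xi_{k-1}\|^2+a_k\langle g_k,v_{k-1}-x^*\rangle .\end{aligned}$$

Since $\xi_k$ is conditionally centered,

$$\tfrac12\mathbb E\|v_k-x^*\|^2\le\mathbb E\Big[\tfrac12\|v_{k-1}-x^*\|^2-a_k\langle g_k,v_{k-1}-x^*\rangle+\tfrac14A_k\big(\|g_k\|^2+\|\xi_k\|^2\big)\Big].$$

Add the two inequalities and telescope. Using $A_i\le(i+1)^2/4$, we get for every $k\le N$

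$$\mathbb E\Big[A_k\varphi_k+\tfrac12\|v_k-x^*\|^2+\tfrac14\sum_{i\le k}A_i\|g_i\|^2\Big]\le\tfrac12R^2+\tfrac34\sum_{i\le k}A_i\,\mathbb E\|\xi_i\|^2\le\tfrac U2 .$$

The three claims follow from $A_i\ge(i+1)^2/8$ and $M(y_N)-F^*=\varphi_N+\frac12\|g_N\|^2$. ∎

**Lemma 8.** $\mathcal E\le800\,U$.

*Proof.* Set $\tilde g_{-1}=0$. The initialization and step 3 give

$$k(u_k+\tilde g_{k-1})=2(v_{k-1}-y_k)\qquad(0\le k\le N).\tag{6}$$

Subtracting consecutive instances of (6) yields

$$(k+3)u_{k+1}=ku_k+r_k,\qquad r_k=k\tilde g_{k-1}-\tfrac32(k+1)\tilde g_k .\tag{7}$$

For a random sequence, write $|b_k|_*=\big(\sum_{k=0}^{N-1}\mathbb E\|b_k\|^2\big)^{1/2}$. Lemma 7 and the centering of $\xi_k$ give

$$|(k+1)g_k|_*\le4\sqrt U,\qquad |(k+1)\tilde g_k|_*\le\sqrt{17U},\qquad |r_k|_*\le\tfrac52\sqrt{17U}\le11\sqrt U .$$

By (7) and convexity of the squared norm, $(k+3)\|u_{k+1}\|^2\le k\|u_k\|^2+\frac13\|r_k\|^2$. Summing over $k$ gives $2|u_k|_*^2\le\frac13|r_k|_*^2$, so $|u_k|_*\le4.5\sqrt U$.

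Equation (7) also reads $(k+3)(u_{k+1}-u_k)=r_k-3u_k$. Hence

$$|(k+1)(u_{k+1}-u_k)|_*\le25\sqrt U .$$

So the terms $\|u_k-u_{k-1}\|^2$ contribute at most $625U$ to $\mathcal E$.

For the remaining terms, sum by parts:

$$\sum_{k=1}^Nk^2\langle g_k-g_{k-1},u_k\rangle=N^2\langle g_N,u_N\rangle-\sum_{k=0}^{N-1}\Big\langle(k+1)g_k,\ (k+1)(u_{k+1}-u_k)+\tfrac{2k+1}{k+1}u_k\Big\rangle .$$

By Cauchy–Schwarz, the last sum contributes at most $4(25+9)U=136U$ in expectation.

For the boundary term, use (6), the inequality $\langle g_N,y_N-x^*\rangle\ge0$, and Lemma 7:

$$\mathbb E\,N^2\langle g_N,u_N\rangle\le\mathbb E\big\langle Ng_N,\ 2(v_{N-1}-x^*)-N\tilde g_{N-1}\big\rangle\le4(2+\sqrt{17})U\le25U .$$

The total is at most $786U$. ∎

### 4.3 Conclusion

Lemmas 6 and 8 give $Z\le2\,\mathbb E\delta_0+U/320$. By (4), $U\le R^2+96\,\mathbb E\delta_0+0.15\,U$. Since $U$ is finite,

$$U\le1.2\,(R^2+96\,\mathbb E\delta_0).$$

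Now $F(z_N)\le M(y_N)+\delta_N$, so Lemma 7 yields

$$\mathbb EF(z_N)-F^*\le\frac{8U+Z}{(N+1)^2}\le\frac{10R^2+2^{10}\,\mathbb E\delta_0}{(N+1)^2}.$$

Since $\operatorname{gap}(x_0;x_0)\le\Delta$, the initialization gives $2^{10}\,\mathbb E\delta_0\le2^{-N-1}\Delta$.

It remains to account for the cutoff. The $\nu_k$ are independent, and $\mathbb E(3/2)^{\nu_k}=2$. By Markov's inequality, the cutoff has probability at most $\big(2(2/3)^6\big)^N\le2^{-N-1}$. On that event the error is $\Delta$, and otherwise the output is unchanged. The cutoff therefore adds at most $2^{-N-1}\Delta$ to the expected error. Restoring $\kappa$ proves the main bound and claim 1.

For claim 2, take $x^*$ to be the minimizer nearest to the starting point, so that $R^2\le2\Delta/\mu$. Let $N$ be the least power of two with $N\ge\max\{2,\sqrt{80\kappa/\mu}\}$. One run then halves the expected error. Restarting $\lceil\log_2(\Delta/\varepsilon)\rceil$ times proves the claim. ∎

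## 5. Proof of Theorem 2

Notation in this section is independent of Sections 2–4. By rescaling, we take $L=3$ and $R^2=4/3$.

The instance has $J$ blocks, each hiding $n$ random signs. The $i$-th sign of a block can be read from $f_i$ only once the preceding block has been approximately located. Gated chains were used for nonconvex lower bounds in [14], and the truncated-oracle argument follows [9]. Here the curvatures of the blocks follow a square-root recursion, which keeps every component convex.

### 5.1 The instance

Let $K=2^9$, $m_0=n$ and $m_j=\sqrt{m_{j-1}}/K$. Then $m_j=K^{-2}(K^2n)^{2^{-j}}$, so

$$n=m_0\ge m_1\ge\dots\ge m_J\ge2^{-18}n^{2^{-J}}\ge1 .$$

For $0\le j\le J$, put $\mu_j=m_j/n\le1$ and $\rho_j=2^{j-J}$. For $1\le j\le J$, put

$$\beta_j=\rho_{j-1}\sqrt{\mu_{j-1}},\qquad t_j=\frac{\rho_j}{\sqrt n\,\beta_j}=\frac2{Km_j},\qquad c_j=\frac{(m_j+1)\,t_j}{\cos t_j}.$$

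Since $m_j\ge1$, we have $0<c_j\le4/(K\cos(2/K))<1/72$.

Write $x=(x_1,\dots,x_J)$ with $x_j\in\mathbb R^n$. For signs $\sigma_1,\dots,\sigma_J\in\{\pm1\}^n$, set $x_j^*=\rho_j\sigma_j/\sqrt n$. Then $\|x^*\|^2=\sum_{j=1}^J\rho_j^2<4/3$.

Define a $C^2$ bump and the gates by

$$\gamma(p)=(1-4\|p\|^2)_+^3,\qquad \gamma_0\equiv1,\qquad \gamma_j(x)=\gamma\big((x_j-x_j^*)/\rho_j\big)\quad(j\ge1).$$

Say that gate $j$ is *closed at $x$* if $\|x_j-x_j^*\|\ge\rho_j/2$. In that case $\gamma_j(x)=0$ and $\nabla\gamma_j(x)=0$.

The components are

$$f_i(x)=Q_i(x)-\sum_{j=1}^Jc_j\beta_j^2\,\sigma_{j,i}\,\gamma_{j-1}(x)\sin\frac{x_{j,i}}{\beta_j},\qquad Q_i(x)=\frac12\sum_{j=1}^J\big(\mu_j\|x_j\|^2+x_{j,i}^2\big).$$

Let $f_i^{[r]}$ be the same function with the sine terms for $j>r$ deleted.

**Lemma 9.** Every $f_i^{[r]}$, including $f_i=f_i^{[J]}$, is strongly convex and $3$-smooth. The average $F$ is minimized at $x^*$, and

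$$F(x)-F^*\ge\tfrac14\mu_J\|x_J-x_J^*\|^2.\tag{8}$$

*Proof.* With $s=(1-4\|p\|^2)_+$,

$$\nabla\gamma=-24s^2p,\qquad \nabla^2\gamma=-24s^2I+384\,s\,pp^{\top}.$$

Thus $\|\nabla\gamma\|\le12$. Since $s\|p\|^2\le1/16$, the Hessian is a difference of two positive semidefinite matrices of norm at most $24$, so $\|\nabla^2\gamma\|\le24$.

The second derivative of $(p,t)\mapsto\gamma(p)\sin t$ in a direction $(a,b)$ therefore has absolute value at most

$$24\|a\|^2+24\|a\||b|+b^2\le36(\|a\|^2+b^2).$$

By the chain rule, the second derivative of the $j$-th sine term in a direction $h$ has absolute value at most

$$36c_j\beta_j^2\Big(\frac{\|h_{j-1}\|^2}{\rho_{j-1}^2}+\frac{h_{j,i}^2}{\beta_j^2}\Big)\le\tfrac12\big(\mu_{j-1}\|h_{j-1}\|^2+h_{j,i}^2\big),$$

where $h_0=0$. These bounds sum to at most $Q_i(h)$, while $\nabla^2Q_i[h,h]=2Q_i(h)$. Hence

$$Q_i(h)\le\nabla^2f_i^{[r]}(x)[h,h]\le3Q_i(h)\le3\|h\|^2.\tag{9}$$

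At $x^*$ every gate has value one and gradient zero, and $x^*_{j,i}=\sigma_{j,i}\beta_jt_j$. Thus

$$\frac{\partial F}{\partial x_{j,i}}(x^*)=\frac{\sigma_{j,i}\beta_j}{n}\big((m_j+1)t_j-c_j\cos t_j\big)=0 .$$

So $x^*$ minimizes $F$. Inequality (8) follows from (9) and Taylor's formula. ∎

### 5.2 Each block costs a quarter of a pass

Draw all signs independently and uniformly, and fix the algorithm's random seed. Let $q=\lfloor n/4\rfloor$. We may assume that the algorithm makes exactly $Jq$ queries. Divide them into $J$ consecutive phases of $q$ queries each.

Consider a *simulated run*, in which each query in phase $r$ is answered using $f_i^{[r]}$ in place of $f_i$. This function depends only on $\sigma_1,\dots,\sigma_{r-1}$ and $\sigma_{r,i}$.

We expose the signs gradually. At the start of phase $r$, expose all of $\sigma_1,\dots,\sigma_{r-1}$. During the phase, expose $\sigma_{r,i}$ when index $i$ is queried. The simulated transcript and the choice of which sign to expose next are determined by the exposed signs. Conditionally on those, the unexposed signs remain independent and uniform.

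Let $x$ be a query point or a returned proximal point in phase $r$, or the final output with $r=J$. Let $j\ge r$. When $x$ is determined, at least $3n/4$ signs of block $j$ are unexposed.

Each unexposed index independently satisfies $\sigma_{j,i}x_{j,i}\le0$ with probability at least $1/2$. Such an index contributes at least $\rho_j^2/n$ to $\|x_j-x_j^*\|^2$. So gate $j$ is closed at $x$ if there are at least $n/4$ such indices. Their expected number is at least $3n/8$, and Hoeffding's inequality gives

$$\mathbb P(\text{gate $j$ is not closed at }x)\le\exp\big(-2(n/8)^2/n\big)=e^{-n/32}.$$

There are at most $J(2Jq+1)\le n^3$ pairs $(x,j)$ to consider, and the hypothesis implies $n\ge2^{36}$. So with probability at least $1/2$, the gate is closed for every such pair.

On this event, $f_i$ and $f_i^{[r]}$ have the same value and gradient at every query point and simulated proximal point of phase $r$. This is because each deleted term contains a gate of index at least $r$.

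In particular, each simulated proximal point satisfies the first-order optimality condition of the true proximal problem over $X$. By strong convexity it is the true proximal point. By induction over the queries, the real and simulated runs coincide.

On the same event, gate $J$ is closed at the output. Since $\rho_J=1$, inequality (8) shows that the error is at least $\mu_J/16$. Averaging over the signs and the seed, and using $LR^2=4$,

$$\mathbb E[F(\hat x)-F^*]\ge\frac{\mu_J}{32}\ge2^{-23}n^{-1+2^{-J}}=2^{-25}LR^2\,n^{-1+2^{-J}}.$$

Some fixed choice of signs attains at least this average. ∎

## 6. Proof of Corollary 3

By definition, $n^{2^{-\Lambda}}\le2+n/T$, with equality if $\Lambda>0$.

*Upper bound.* If $n/T\ge2$, take $J=\lceil\Lambda\rceil+1$. Then $n^{2^{-J}}\le\sqrt{2+n/T}\le n/T$, so the first bound of (SJM) gives error at most $\varepsilon$. If $n/T<2$, then $\Lambda\ge\log_2\log_2n-1$, and the second bound of (SJM) suffices.

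*Lower bound.* By (WS), it remains to prove an $\Omega(n\Lambda)$ bound when $\Lambda\ge6$. Take $J=\lfloor\Lambda\rfloor-5\ge1$. Then

$$n^{2^{-J}}\ge(2+n/T)^{32}>\max\{2^{18},\ 2^{25}n/T\}.$$

By Theorem 2, every algorithm with at most $J\lfloor n/4\rfloor$ queries has expected error greater than $LR^2/T=\varepsilon$ on some instance. Since $J\lfloor n/4\rfloor=\Omega(n\Lambda)$, the corollary follows. ∎
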